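\documentclass[a4paper]{amsart}

\usepackage{a4wide}
\usepackage{amssymb,mathtools,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\Delta t}
\newcommand{\dx}{\Delta x}
\newcommand{\diff}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Symmetric error bounds for HJB equations]{Symmetric error bounds for monotone approximations of parabolic Hamilton-Jacobi-Bellman equations}
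\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider general monotone schemes for degenerate parabolic Hamilton-Jacobi-Bellman (HJB) equations with Lipschitz coefficients, in bounded domains with strong Dirichlet conditions and in the whole space. If $E$ is the consistency error for functions which are smooth at scale $\eps$, the known error bounds are of order $\eps+E$ on one side, but only $\eps^{1/3}+E$ on the other. We prove the bound $\eps+E$ on both sides and show that it is attained. The proof uses neither a switching system nor any regularity of the numerical solution. It combines a sup-convolution over measures with a smooth subsolution whose residuals satisfy a Harnack inequality. The order of convergence improves from $1/5$ to $1/2$ for the Kushner-Dupuis scheme, and from $1/10$ to $1/4$ for the truncated semi-Lagrangian scheme.
\end{abstract}

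\maketitle

\section{Introduction}

This paper is concerned with the accuracy of monotone schemes for the Hamilton-Jacobi-Bellman (HJB) equation
\begin{align}
\label{E} u_t+F(t,x,u,Du,D^2u)&=0 &&\text{in } Q_T:=(0,T]\times\Omega,\\
\label{IC} u(0,x)&=\Psi_0(x) &&\text{for } x\in\overline\Omega,\\
\label{BC} u(t,x)&=\Psi_1(t,x) &&\text{for } (t,x)\in(0,T]\times\partial\Omega,
\end{align}
where
\[
F(t,x,r,q,X):=\sup_{\alpha\in\A}\big\{-\tr[a^\alpha(t,x)X]-b^\alpha(t,x)\cdot q-c^\alpha(t,x)r-\ell^\alpha(t,x)\big\}
\]
and the matrices $a^\alpha\ge0$ may be singular. The set $\Omega\subset\R^d$ is either open and bounded, or equal to $\R^d$, in which case \eqref{BC} is void.

As in \cite{BS,BJ07}, a scheme on a grid $\G_h\subset\overline Q_T$ is written as
\begin{equation}\label{S}
S(h,t,x,u_h(t,x),[u_h]_{t,x})=0\qquad\text{in } \G_h^+:=\G_h\cap Q_T,
\end{equation}
with $u_h$ prescribed on $\partial^*\G_h:=\G_h\setminus Q_T$. Here $[u_h]_{t,x}$ stands for the values of $u_h$ at the other nodes. Let $E(h,\eps)$ be the consistency error for functions whose derivatives are as large as those of a Lipschitz function mollified at scale $\eps$. For exact initial and boundary data, the known estimate for general monotone schemes is
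\begin{equation}\label{old}
-C\inf_{\eps}\big(\eps^{1/3}+E(h,\eps)\big)\le u-u_h\le C\inf_{\eps}\big(\eps+E(h,\eps)\big).
\end{equation}
It is due to Barles and Jakobsen \cite{BJ07} on $\R^d$. In bounded domains which admit a barrier function, it is the main result of Picarelli, Reisinger and Rotaetxe Arto \cite[Theorems 4.6 and 4.10]{PRR}. We prove, in both settings, that
\begin{equation}\label{new}
|u-u_h|\le C\inf_{\eps}\big(\eps+E(h,\eps)\big);
\end{equation}
see Theorem \ref{thm:main}. Example \ref{ex:sharp} shows that neither side of \eqref{new} can be improved.

The upper bound in \eqref{old} goes back to Krylov \cite{Kr97,Kr00}, who used the convexity of $F$ to produce smooth subsolutions by shaking the coefficients and mollifying. There is no such construction of supersolutions, and two substitutes have been used for the lower bound.

The first is to shake and mollify the numerical solution. This leads to symmetric bounds, but requires Lipschitz and continuous dependence estimates for the scheme, which are available only in special cases. Krylov \cite{Kr05} obtained the order $\dt^{1/4}+\dx^{1/2}$ in this way for difference schemes whose weights have Lipschitz square roots. See \cite{DK07} for domains and \cite{BJ02,DJ} for semi-Lagrangian schemes on $\R^d$.

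The second is to approximate the control problem, either by piecewise constant policies \cite{Kr00,JPR} or by a switching system \cite{BJ05,BJ07,PRR}. Switching systems cover all monotone schemes, but their rate of convergence in the switching cost introduces the exponent $1/3$ in \eqref{old}. For standard finite differences the result is the order $\dt^{1/10}+\dx^{1/5}$. The same loss appears in the recent analysis of boundary-stopped cubature schemes by Xu and Yue \cite{XY}. We know of no earlier improvement of \eqref{old} for general schemes.

We take a different route. Monotonicity and consistency say that $u_h$ is an approximate viscosity subsolution, but only with respect to test functions which are smooth at scale $\eps$. The Crandall-Ishii lemma, which needs test functions at arbitrarily small scales, therefore does not apply. We replace it by a sup-convolution in which the supremum runs over measures rather than points. A maximising measure is supported where one smooth function touches $u_h$ from above, and the Hessian of the sup-convolution dominates the integral of the Hessians of that function (Lemma \ref{lem:jet}). We apply this to the difference between $u_h$ and a smooth approximate subsolution $W$. The residuals of $W$ at the contact points are not small. However, we can choose $W$ so that they satisfy a Harnack inequality (Theorem \ref{thm:W}), and they are then absorbed by the supersolution property of $u$ at a single point.

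Several ingredients are borrowed. The assumptions on the scheme are from \cite{BJ07,PRR}, and the use of the barrier is from \cite{DK07,PRR}. The first two steps in the construction of $W$ are a variant of Krylov's regularisation, based on the standard sup-convolution of subsolutions \cite{CIL,Ishii}. Viewing numerical solutions as subsolutions for a restricted class of test functions is an idea of Caffarelli and Souganidis \cite{CS}, who treated uniformly elliptic equations. The optimality conditions in Lemma \ref{lem:max} are of the kind known for capacity-achieving inputs of Gaussian channels \cite{Smith}. The exponential tilt in Lemma \ref{lem:jet} was suggested by linear filtering and by stochastic localisation \cite{Eldan}.

Section \ref{sec:def} fixes the notation and the assumptions on the equation. The two regularisations are developed and combined in Section \ref{sec:reg}, which makes no reference to a scheme. The error bounds are proved in Section \ref{sec:err}. Section \ref{sec:ex} applies them to concrete schemes and shows their optimality, and Section \ref{sec:concl} lists some remaining questions.

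\section{Definitions and known results for HJB equations}\label{sec:def}

We write $z=(t,x)\in\R^n$, where $n:=d+1$, and use $D$ for derivatives in $x$. For $\delta\in(0,1]$, let
\[
|g|_0:=\sup|g|,\qquad [g]_\delta:=\sup_{(t,x)\ne(s,y)}\frac{|g(t,x)-g(s,y)|}{(|x-y|+|t-s|^{1/2})^\delta},\qquad |g|_\delta:=|g|_0+[g]_\delta.
\]
By $C^2_\delta$ we mean the functions on $[0,T]\times\R^d$ with $\sum_{2j+|\beta|\le2}|\partial_t^jD^\beta g|_\delta<\infty$. A function on $\overline Q_T$ belongs to $C^2_\delta$ if it is the restriction of such a function. For Lipschitz domains, standard extension theorems show that this is the same as the intrinsic definition.

Let $d_\Omega(x):=\dist(x,\partial\Omega)$, with $d_\Omega=\infty$ if $\Omega=\R^d$, and $\Omega^\eps:=\{x\in\Omega: d_\Omega(x)>\eps\}$. Throughout, $\eps\in(0,1]$. We set
\[
\Pi_\eps(t,x):=(t/\eps^2,x/\eps),\qquad \|z\|_\eps:=|\Pi_\eps z|,
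\]
and note that
\begin{equation}\label{lip}
|g(z)-g(z')|\le 2[g]_1\,\eps\,(1+\|z-z'\|_\eps).
\end{equation}
We abbreviate $F[\varphi]:=F(t,x,\varphi,D\varphi,D^2\varphi)$ and
\[
\D^\alpha\varphi:=\varphi_t-\tr[a^\alpha D^2\varphi]-b^\alpha\cdot D\varphi .
\]

\begin{definition}[\,{\bf Smoothness at scale $\eps$}\,]\label{def:C}
Fix an integer $N\ge2$. A function $\varphi\in C^\infty(\R^n)$ belongs to $\cC_\eps(K)$ if $|\varphi|\le K$ on $\overline Q_T$ and
\[
|\partial_t^jD^\beta\varphi|_0\le K\eps^{1-2j-|\beta|}\qquad\text{for } 1\le j+|\beta|\le N.
\]
\end{definition}

The following assumptions correspond to (A1)--(A3) and (A5) in \cite{PRR}. If $\Omega=\R^d$, only the first one is imposed.

\smallskip
\noindent{\bf (A1) (Coefficients)} $\A$ is a compact metric space, $a^\alpha=\frac12\sigma^\alpha(\sigma^\alpha)^T$ with $d\times P$ matrices $\sigma^\alpha$, and
$|\Psi_0|_1+|\sigma^\alpha|_1+|b^\alpha|_1+|c^\alpha|_1+|\ell^\alpha|_1\le C_0$ for all $\alpha\in\A$.

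\smallskip
\noindent{\bf (A2) (Barrier)} For some $\delta\in(0,1]$ there is $\zeta\in C^2_\delta$, positive in $Q_T$ and zero on $(0,T]\times\partial\Omega$, such that $\D^\alpha\zeta-c^\alpha\zeta\ge1$ in $Q_T$ for all $\alpha\in\A$.

\smallskip
\noindent{\bf (A3) (Boundary data)} $\Psi_1\in C^2_\delta$, and $|\Psi_0-\Psi_1(0,\cdot)|\le C_1\zeta(0,\cdot)$ on $\overline\Omega$.

\smallskip
These are assumed from now on. Constants denoted by $C$ may change from line to line. They depend only on $d,P,T,N$, the data in (A1)--(A3) and, from Section \ref{sec:err} on, the constant $\mu$ in (S1). They never depend on $\eps$, $\alpha$ or the grid.

\begin{definition}[\,{\bf Viscosity solution}\,]
A bounded continuous function $u$ on $\overline Q_T$ solves \eqref{E}--\eqref{BC} if \eqref{IC} and \eqref{BC} hold pointwise and, for all $\varphi\in C^{1,2}$, the expression $\varphi_t+F(t,x,u,D\varphi,D^2\varphi)$ is non-positive at local maxima and non-negative at local minima of $u-\varphi$ in $Q_T$.
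\end{definition}

The next result is the scalar case of \cite[Theorems 3.5 and 3.7]{PRR}. For $\Omega=\R^d$ it is contained in \cite[Proposition 2.1]{BJ07}.

\begin{theorem}[\,{\bf Well-posedness}\,]\label{thm:wp}
Problem \eqref{E}--\eqref{BC} has a unique solution $u$, and $|u|_1\le C$. If $\Omega$ is bounded, then $|u-\Psi_1|\le C\zeta$ in $\overline Q_T$.
\end{theorem}

We absorb the zero order term into the source by setting $f^\alpha:=\ell^\alpha+c^\alpha u$. Then $|f^\alpha|_1\le C$, the function $u$ is a viscosity solution of $\sup_\alpha\{\D^\alpha u-f^\alpha\}=0$ in $Q_T$, and
\begin{equation}\label{FD}
\Big|\varphi_t+F[\varphi]-\sup_\alpha\{\D^\alpha\varphi-f^\alpha\}\Big|\le C_0|\varphi-u|\qquad\text{in } Q_T
\end{equation}
for smooth $\varphi$.

\section{Regularisation of subsolutions}\label{sec:reg}

\subsection{Preliminary results}

Our kernels will not have compact support, so we first continue $u$ across the boundary as a subsolution.

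\begin{lemma}[\,{\bf Extension}\,]\label{lem:ext}
The functions $\sigma^\alpha,b^\alpha,f^\alpha$ and $u$ have extensions to $\R^n$ with $|\cdot|_1$ norms at most $C$, such that the extension $U$ of $u$ is a viscosity subsolution of $\D^\alpha U=f^\alpha$ in $(0,T)\times\R^d$ for every $\alpha$.
\end{lemma}

\begin{proof}
Extend $\sigma^\alpha,b^\alpha,f^\alpha$ by Theorem \ref{thm:mcshane}. It suffices to define $U$ for $0\le t\le T$, and then to continue it constantly in time. This settles the case $\Omega=\R^d$.

Let $\Omega$ be bounded and $\underline u:=\Psi_1-K\zeta$. By (A2) and continuity, $\D^\alpha\zeta\ge1$ on $[0,T]\times\partial\Omega$. We can therefore fix $K$ such that $\underline u\le u$ in $\overline Q_T$ and $\D^\alpha\underline u-f^\alpha\le-1$ on $[0,T]\times\partial\Omega$. Since $|\D^\alpha\underline u-f^\alpha|_\delta\le C$, it follows that
\[
\D^\alpha\underline u-f^\alpha\le C\min\{1,\dist(x,\Omega)\}\qquad\text{in }[0,T]\times(\R^d\setminus\Omega).
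\]
We add the right-hand side to $f^\alpha$, which does not change $f^\alpha$ on $\overline Q_T$. Then $\D^\alpha\underline u\le f^\alpha$ for $x\notin\Omega$.

Put $U:=u$ for $x\in\Omega$ and $U:=\underline u$ for $x\notin\Omega$. As $u=\underline u$ on the lateral boundary, $|U|_1\le C$. As $U\ge\underline u$, a function which touches $U$ from above at a point with $x\notin\Omega$ also touches $\underline u$ from above there. Hence $U$ is a subsolution.
\end{proof}

\subsection{A smooth subsolution with slowly varying residuals}

\begin{theorem}[\,{\bf Harnack inequality for the residuals}\,]\label{thm:W}
There is a constant $C_2>0$ such that for every $\eps\in(0,1]$ there exists $W\in\cC_\eps(C_2)$ with $|W-u|\le C_2\eps$ in $\overline Q_T$, for which the functions
\[
r^\alpha:=f^\alpha-\D^\alpha W+C_2\eps
\]
satisfy
\begin{equation}\label{harnack}
0\le r^\alpha(z)\le 2e^{\|z-z_0\|_\eps}\,r^\alpha(z_0)\qquad\text{for all } z,z_0\in\R^n,\ \alpha\in\A.
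\end{equation}
\end{theorem}

\begin{proof}
For a constant triple $\vartheta=(\sigma,b,f)\in\R^{d\times P}\times\R^d\times\R$, let
\[
R_\vartheta\varphi:=f+b\cdot D\varphi+\tfrac12\tr[\sigma^TD^2\varphi\,\sigma]-\varphi_t .
\]
Write $\vartheta^\alpha:=(\sigma^\alpha,b^\alpha,f^\alpha)$ and $m^\alpha(\vartheta,z):=\eps+\eps^{-1}|\vartheta-\vartheta^\alpha(z)|^2$. By \eqref{lip},
\begin{equation}\label{mm}
m^\alpha(\vartheta,z')\le2m^\alpha(\vartheta,z)+C\eps(1+\|z-z'\|_\eps^2).
\end{equation}

\emph{Step 1: sup-convolution.} With $U$ from Lemma \ref{lem:ext}, define
\[
U^\eps(z):=\max_{z'\in\R^n}\Big\{U(z')-\frac\eps2\|z-z'\|_\eps^2\Big\}.
\]
By \eqref{lip}, every maximiser satisfies $\|z-z'\|_\eps\le\rho$ for a constant $\rho$, and $0\le U^\eps-U\le C\eps$. The function $U^\eps+\frac\eps2\|\cdot\|^2_\eps$ is convex, so $U^\eps$ is twice differentiable almost everywhere (Theorem \ref{thm:alex}). Let $z=(t,x)$ be such a point and $z'=(t',x')$ a maximiser. Then, at $z$,
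\begin{equation}\label{crude}
\begin{gathered}
DU^\eps=\frac{x'-x}{\eps},\qquad \partial_tU^\eps=\frac{t'-t}{\eps^3},\\
|DU^\eps|\le\rho,\qquad |\partial_tU^\eps|\le\frac\rho\eps,\qquad X:=D^2U^\eps\ge-\frac1\eps I.
\end{gathered}
\end{equation}
Let $Z:=(I+\frac\eps2X)^{-1}$. For all $(s,y)$,
\[
U(t'+s,x'+y)\le U^\eps(t+s,x+Zy)+\frac{|x'-x+(I-Z)y|^2}{2\eps}+\frac{|t'-t|^2}{2\eps^3},
\]
with equality at $(0,0)$. Expanding the right-hand side shows that
\[
(\partial_tU^\eps(z),DU^\eps(z),Y)\in\mathcal P^{2,+}U(z'),\qquad Y:=ZXZ+\frac1\eps(I-Z)^2.
\]
For $\nu\in\R^d$, the convex function $\tilde\nu\mapsto\tilde\nu^TX\tilde\nu+\frac2\eps|\nu-\tilde\nu|^2$ is minimal at $\tilde\nu=Z\nu$. Therefore
\[
\nu^TY\nu\le\tilde\nu^TX\tilde\nu+\frac2\eps|\nu-\tilde\nu|^2\qquad\text{for all }\nu,\tilde\nu\in\R^d.
\]
Suppose that $t\in I_\eps:=(\rho\eps^2,T-\rho\eps^2)$, so that $0<t'<T$. We use the subsolution inequality for $U$ at $z'$, and take for $\nu$ and $\tilde\nu$ corresponding columns of $\sigma^\alpha(z')$ and $\sigma$. This gives, for all $\alpha$ and $\vartheta$,
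\[
R_\vartheta U^\eps(z)\ge-C|\vartheta-\vartheta^\alpha(z')|-\eps^{-1}|\vartheta-\vartheta^\alpha(z')|^2\ge-Cm^\alpha(\vartheta,z),
\]
where the last step uses \eqref{mm}. If $t\notin I_\eps$, then \eqref{crude} still gives
\[
R_\vartheta U^\eps(z)\ge-C\eps^{-1}(1+|\vartheta|^2)\ge-C_3\eps^{-1}-Cm^\alpha(\vartheta,z)
\]
for a constant $C_3$. Now let
\[
V(t,x):=U^\eps(t,x)-\frac{C_3}{\eps}\int_0^t\mathbf 1_{\R\setminus I_\eps}(s)\diff s .
\]
Then $|V-u|\le C\eps$ in $\overline Q_T$, and $|V(z)-V(z')|\le C\eps\|z-z'\|_\eps$ for all $z,z'$. The singular part of the distributional Hessian of $U^\eps$ is non-negative, so
\begin{equation}\label{RV}
R_\vartheta V\ge-Cm^\alpha(\vartheta,\cdot)\qquad\text{as distributions on }\R^n,\text{ for all }\alpha,\vartheta.
\end{equation}

\emph{Step 2: mollification.} Let $k(\xi):=c\exp(-\sqrt{1+|\xi|^2})$ have integral one on $\R^n$. Put $k_\eps:=\eps^{-d-2}k\circ\Pi_\eps$ and $W:=V*k_\eps$. The Lipschitz bound for $V$ yields $|W-V|\le C\eps$ and $W\in\cC_\eps(C)$. Since $R_\vartheta$ has constant coefficients, \eqref{RV} and \eqref{mm} imply
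\begin{equation}\label{RW}
R_\vartheta W(z)\ge-Cm^\alpha(\vartheta,z)\qquad\text{for all } z,\alpha,\vartheta.
\end{equation}
For $\vartheta=\vartheta^\alpha(z)$, this reads $f^\alpha-\D^\alpha W\ge-C\eps$.

\emph{Step 3: comparison of residuals.} Fix $\alpha,z,z_0$, and let $s:=\|z-z_0\|_\eps$ and $\vartheta_0:=\vartheta^\alpha(z_0)$. By \eqref{RV} and \eqref{mm},
\[
G:=R_{\vartheta_0}V+C\eps(1+\|\cdot-z_0\|_\eps^2)
\]
is a non-negative measure if $C$ is large enough. As $\log k$ is $1$-Lipschitz, $k_\eps(z-\cdot)\le e^sk_\eps(z_0-\cdot)$. Hence
\begin{equation}\label{frozen}
R_{\vartheta_0}W(z)\le(G*k_\eps)(z)\le e^s(G*k_\eps)(z_0)\le e^s\big(R_{\vartheta_0}W(z_0)+C\eps\big).
\end{equation}
To move the coefficients from $z_0$ to $z$, let $\vartheta_1:=\vartheta^\alpha(z)$, $\vartheta_2:=2\vartheta_0-\vartheta_1$ and $\tilde\sigma:=\sigma^\alpha(z)-\sigma^\alpha(z_0)$. Then
\[
R_{\vartheta_1}W+R_{\vartheta_2}W=2R_{\vartheta_0}W+\tr[\tilde\sigma^TD^2W\tilde\sigma].
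\]
By \eqref{lip}, $|\vartheta_1-\vartheta_0|\le C\eps(1+s)$. The trace is thus at most $C\eps(1+s)^2$, and \eqref{RW} gives $R_{\vartheta_2}W(z)\ge-C\eps(1+s)^2$. With \eqref{frozen} and $(1+s)^2\le2e^s$, we obtain
\[
(f^\alpha-\D^\alpha W)(z)\le2e^s\big((f^\alpha-\D^\alpha W)(z_0)+C\eps\big).
\]
This implies the second inequality in \eqref{harnack} whenever $C_2\ge2C$. The other assertions also hold for all large $C_2$.
\end{proof}

\subsection{A sup-convolution over measures}

In this subsection we work at unit scale and make no distinction between time and space. We write $\nabla$ for the gradient in $\R^n$ and $\gamma_s$ for the centred Gaussian density with covariance $sI$. Let
\[
H(g):=g-\log(1+g),\qquad\text{so that}\qquad H'(g)=\frac g{1+g},\quad H''(g)=\frac1{(1+g)^2}\qquad(g\ge0).
\]
Let $\Gamma\subset\R^n$ be compact and non-empty, and let $w:\Gamma\to[0,\frac12]$ be continuous. Given $\xi\in\R^n$ and a finite non-negative measure $\pi$ on $\Gamma$, with total mass $|\pi|$, define
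\[
g_{\pi,\xi}(\eta):=\frac{(\pi*\gamma_1)(\eta)}{\gamma_3(\eta-\xi)},\qquad
J(\pi,\xi):=\int w\diff\pi-\int_{\R^n}H(g_{\pi,\xi}(\eta))\,\gamma_3(\eta-\xi)\diff\eta .
\]
Because $\Gamma$ is compact, $g_{\pi,\xi}$ is a Schwartz function. This justifies all differentiations under the integral sign below. Our regularisation of $w$ is
\begin{equation}\label{what}
\widehat w(\xi):=\sup_\pi J(\pi,\xi).
\end{equation}

\begin{lemma}[\,{\bf Maximising measures}\,]\label{lem:max}
There are constants $0<\kappa<1\le M$, depending only on $n$, with the following properties. The function $\widehat w$ is continuous, and $\widehat w(\xi)\ge\kappa$ if $\xi\in\Gamma$ and $w(\xi)\ge\frac14$. For each $\xi\in\R^n$ the supremum in \eqref{what} is attained. If $\pi$ is a maximiser and $\phi:=\gamma_1*H'(g_{\pi,\xi})$, then:
\begin{enumerate}[\rm(i)]
\item $0\le\phi\le1$, and each derivative of $\phi$ is bounded in terms of $n$ and its order;
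\item $w\le\phi$ on $\Gamma$, with equality on $\supp\pi$;
\item $\int e^{|y-\xi|}\diff\pi(y)\le M$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Jensen's inequality, $J(\pi,\xi)\le\frac12|\pi|-H(|\pi|)$. For $|\pi|\ge3$ this is less than $J(0,\xi)=0$, so we may restrict $\pi$ to the weakly compact set $\{|\pi|\le3\}$. There $J$ is jointly continuous by dominated convergence, since $0\le H(g)\le g$. Hence maximisers exist and $\widehat w$ is continuous. If $w(\xi)\ge\frac14$, then $H(g)\le g^2/2$ gives, for the Dirac mass $\delta_\xi$ and $s\ge0$,
\[
J(s\delta_\xi,\xi)\ge\frac s4-\frac{s^2}2\int\frac{\gamma_1^2}{\gamma_3}=\frac s4-\frac{s^2}2\Big(\frac95\Big)^{n/2}.
\]
We can thus take $\kappa:=\frac1{32}(5/9)^{n/2}$.

Property (i) holds because $0\le H'\le1$. For $y\in\Gamma$, the right derivative of $J(\pi+s\delta_y,\xi)$ at $s=0$ is $w(y)-\phi(y)$, and it is non-positive. The derivative of $J(s\pi,\xi)$ at $s=1$ is $\int(w-\phi)\diff\pi$, and it is zero. This proves (ii).

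For (iii), choose $r$ with $\int_{B_r}\gamma_1=\frac34$, and let $y\in\supp\pi$. If $g_{\pi,\xi}>2$ throughout the ball $B_r(y)$, then $\phi(y)>\frac23\cdot\frac34=\frac12$, which contradicts (ii). So $g_{\pi,\xi}(\eta)\le2$ for some $\eta\in B_r(y)$. With constants depending only on $n$,
\[
\pi(B_1(y))\le C(\pi*\gamma_1)(\eta)\le2C\gamma_3(\eta-\xi)\le C'e^{-|y-\xi|^2/7}.
\]
Divide $\R^n$ into congruent cubes of diameter $\frac12$. Each cube which meets $\supp\pi$ lies in such a ball $B_1(y)$, and summing over the cubes gives (iii).
\end{proof}

The next lemma plays the part of the Crandall-Ishii lemma. The quadratic error in \eqref{jet2} is what allows us to treat Lipschitz diffusion coefficients.

\begin{lemma}[\,{\bf Second order inequality}\,]\label{lem:jet}
Let $\pi$ be a maximiser for $\widehat w(\xi_0)$, and let $\phi$ be as in Lemma \ref{lem:max}. There is $\chi\in C^\infty(\R^n)$ with $\chi\le\widehat w$ and $\chi(\xi_0)=\widehat w(\xi_0)$, such that
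\begin{align}
\label{jet1}\int\nabla\phi\diff\pi&=\nabla\chi(\xi_0),\\
\label{jet2}\int\nu^T\nabla^2\phi\,\nu\diff\pi&\le\nu_0^T\nabla^2\chi(\xi_0)\,\nu_0+C\int|\nu-\nu_0|^2\diff\pi
\end{align}
for all $\nu_0\in\R^n$ and all continuous $\nu:\Gamma\to\R^n$. Here $C$ depends only on $n$.
\end{lemma}

\begin{proof}
We may assume $\xi_0=0$. Write $g:=g_{\pi,0}$ and $\psi:=H'(g)$, and set
\[
\diff\pi_\xi(y):=e^{\xi\cdot y/2-|\xi|^2/4}\diff\pi(y),\qquad \chi(\xi):=J(\pi_\xi,\xi).
\]
Then $\chi\le\widehat w$, with equality at $0$. Comparing exponents shows that
\[
e^{\xi\cdot y/2-|\xi|^2/4}\,\frac{\gamma_1(\eta-y)}{\gamma_3(\eta-\xi)}=\frac{\gamma_1(\eta+\xi/2-y)}{\gamma_3(\eta+\xi/2)},
\]
and hence $g_{\pi_\xi,\xi}(\eta)=g(\eta+\xi/2)$. Since $w=\phi$ on $\supp\pi$,
\[
\int w\diff\pi_\xi=\int\psi\,(\pi_\xi*\gamma_1)\diff\eta=\int\psi(\eta)\,g(\eta+\xi/2)\,\gamma_3(\eta-\xi)\diff\eta .
\]
After a translation of $\eta$, we arrive at
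\[
\chi(\xi)=\int\Big[\psi(\eta+\xi)\,g\big(\eta+\tfrac32\xi\big)-H\big(g\big(\eta+\tfrac32\xi\big)\big)\Big]\gamma_3(\eta)\diff\eta .
\]
In particular, $\chi$ is smooth. Let $\partial:=\nu_0\cdot\nabla$. Using $\psi=H'(g)$ and $\partial\psi=H''(g)\,\partial g$, we find
\[
\partial\chi(0)=\int g\,\partial\psi\;\gamma_3\diff\eta,\qquad
\partial^2\chi(0)=\int\Big[g\,\partial^2\psi+\Big(3-\frac94\Big)\partial\psi\,\partial g\Big]\gamma_3\diff\eta .
\]
As $g\gamma_3=\pi*\gamma_1$ and $\phi=\gamma_1*\psi$, the first identity gives \eqref{jet1}. In the second, we use $\partial\psi\,\partial g=(1+g)^2(\partial\psi)^2\ge4g(\partial\psi)^2$ to get
\[
\partial^2\chi(0)\ge\int\big[\partial^2\phi+3\,\gamma_1*(\partial\psi)^2\big]\diff\pi .
\]
For a unit vector $e$ we have $\int(e\cdot\nabla\gamma_1)^2/\gamma_1=1$. The Cauchy-Schwarz inequality then gives
\[
|e\cdot\nabla\partial\phi|^2=|(e\cdot\nabla\gamma_1)*\partial\psi|^2\le\gamma_1*(\partial\psi)^2 .
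\]
Consequently,
\[
\nu_0^T\nabla^2\chi(0)\,\nu_0\ge\int\big[\nu_0^T\nabla^2\phi\,\nu_0+3|\nabla^2\phi\,\nu_0|^2\big]\diff\pi .
\]
Finally, every symmetric matrix $X$ satisfies
\[
\nu^TX\nu\le\nu_0^TX\nu_0+3|X\nu_0|^2+\big(\tfrac13+|X|\big)|\nu-\nu_0|^2.
\]
We apply this with $X=\nabla^2\phi(y)$, which is bounded by Lemma \ref{lem:max}(i), and obtain \eqref{jet2}.
\end{proof}

\subsection{A comparison result with smooth test functions}

We now combine the two regularisations. The result concerns an arbitrary function on an arbitrary closed set. For $L\ge1$, we denote a layer along the parabolic boundary by
\[
\Sigma_{L,\eps}:=\{(t,x)\in\overline Q_T:\ t\le L\eps^2\ \text{ or }\ d_\Omega(x)\le L\eps\}.
\]
We also fix a smooth function $\omega_0:\R^d\to[0,1]$ with $\omega_0(0)=0$ and $\omega_0(x)=1$ for $|x|\ge1$. Its only purpose is to provide compactness when $\Omega=\R^d$.

\begin{theorem}[\,{\bf Touching at scale $\eps$}\,]\label{thm:touch}
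There are constants $L,\bar K,C_4\ge1$ such that the following holds for all $\eps\in(0,1]$. Let $\G\subset\overline Q_T$ be closed, and let $v:\G\to\R$ be bounded and continuous, with
\[
\sup_\G(v-u)=0,\qquad v-u\le-L\eps\quad\text{on }\G\cap\Sigma_{L,\eps}.
\]
Then there exist $\varphi\in\cC_\eps(\bar K)$ and $\bar z\in\G\setminus\Sigma_{L,\eps}$ such that
\[
v\le\varphi\ \text{ on }\G,\qquad v(\bar z)=\varphi(\bar z),\qquad(\varphi_t+F[\varphi])(\bar z)\ge-C_4\eps .
\]
\end{theorem}

\begin{proof}
Take $W$, $r^\alpha$, $C_2$ from Theorem \ref{thm:W} and $\kappa$, $M$ from Lemma \ref{lem:max}. Set
\[
\Lambda:=8MC_2/\kappa,\qquad L:=1+2C_2+\Lambda/2+\log(M/\kappa).
\]

\emph{Step 1: normalisation.} Let $m:=\sup_\G(v-W)$, so that $|m|\le C_2\eps$. Choose $z_1=(t_1,x_1)\in\G$ with $(v-W)(z_1)\ge m-\Lambda\eps/4$, and put $\omega(x):=\omega_0(x-x_1)$. On $\G$, define
\[
\tilde w:=\frac{v-W-m}{\Lambda\eps}+\frac12-\omega .
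\]
Then $\tilde w\le\frac12$ and $\tilde w(z_1)\ge\frac14$, and $\mathcal K:=\{z\in\G:\tilde w(z)\ge0\}$ is compact. On $\G\cap\Sigma_{L,\eps}$ we have $v-W-m\le(2C_2-L)\eps<-\Lambda\eps/2$, so $\mathcal K$ does not meet $\Sigma_{L,\eps}$. Let $\widehat w$ be given by \eqref{what} for $\Gamma:=\Pi_\eps\mathcal K$ and $w:=\tilde w\circ\Pi_\eps^{-1}$.

\emph{Step 2: an interior maximum.} On $\overline Q_T$, consider the continuous function
\[
\Theta:=\Lambda\eps\,\widehat w\circ\Pi_\eps+2M(W-u).
\]
Suppose that $\Theta(z)\ge\Theta(z_1)$. Since $\widehat w(\Pi_\eps z_1)\ge\kappa$, we have
\[
\widehat w(\Pi_\eps z)\ge\kappa-4MC_2/\Lambda=\kappa/2 .
\]
As $J(\pi,\cdot)\le|\pi|/2$, any maximiser for $\widehat w(\Pi_\eps z)$ has mass at least $\kappa$. Lemma \ref{lem:max}(iii) then implies $\dist(\Pi_\eps z,\Gamma)\le\log(M/\kappa)<L$. Thus $z$ lies in a bounded set and, since $\mathcal K\cap\Sigma_{L,\eps}=\emptyset$, it is not on the parabolic boundary. Therefore $\Theta$ attains its maximum at some $z_0\in Q_T$.

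Let $\pi$ be a maximiser for $\widehat w(\Pi_\eps z_0)$, and let $\phi$ and $\chi$ be given by Lemmas \ref{lem:max} and \ref{lem:jet}. Put $\phi_\eps:=\Lambda\eps\,\phi\circ\Pi_\eps$ and $\chi_\eps:=\Lambda\eps\,\chi\circ\Pi_\eps$. From now on we regard $\pi$ as a measure on $\mathcal K$, so that
\begin{equation}\label{mass}
|\pi|\ge\kappa,\qquad\int e^{\|z-z_0\|_\eps}\diff\pi(z)\le M .
\end{equation}

\emph{Step 3: choice of the control.} We have $\chi_\eps+2M(W-u)\le\Theta\le\Theta(z_0)$, with equalities at $z_0$. Hence $u-W-\chi_\eps/(2M)$ has a minimum at $z_0$. Since $u$ is a supersolution, there is $\alpha\in\A$ with $\D^\alpha(W+\chi_\eps/(2M))-f^\alpha\ge-\eps$ at $z_0$. By the definition of $r^\alpha$, and then by \eqref{harnack} and \eqref{mass},
\begin{equation}\label{absorb}
\D^\alpha\chi_\eps(z_0)\ge2Mr^\alpha(z_0)-C\eps\ge\int r^\alpha\diff\pi-C\eps .
\end{equation}

\emph{Step 4: transfer to the contact points.} We use \eqref{jet1} for the time derivative and the drift. For the diffusion we use \eqref{jet2} with $\nu=(0,\sigma_j^\alpha(z))$ and $\nu_0=(0,\sigma^\alpha_j(z_0))$, where $\sigma_j^\alpha$ runs through the columns of $\sigma^\alpha$. As $|D\phi_\eps|\le C$, the result is
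\begin{align*}
\int\D^\alpha\phi_\eps\diff\pi
&\ge\D^\alpha\chi_\eps(z_0)-C\int\Big(|b^\alpha-b^\alpha(z_0)|+\frac1\eps|\sigma^\alpha-\sigma^\alpha(z_0)|^2\Big)\diff\pi\\
&\ge\D^\alpha\chi_\eps(z_0)-C\eps,
\end{align*}
by \eqref{lip} and \eqref{mass}. Together with \eqref{absorb}, this yields
\[
\int\big(\D^\alpha(W+\phi_\eps)-f^\alpha\big)\diff\pi\ge\int(\D^\alpha\phi_\eps-r^\alpha)\diff\pi\ge-C\eps .
\]
Since $|\pi|\ge\kappa$, there is $\bar z\in\supp\pi\subset\mathcal K$ at which $\D^\alpha(W+\phi_\eps)-f^\alpha\ge-C\eps/\kappa$.

Finally, let
\[
\varphi:=W+m+\phi_\eps+\Lambda\eps\big(\omega-\tfrac12\big).
\]
By Lemma \ref{lem:max}(i), $\varphi\in\cC_\eps(\bar K)$ for a constant $\bar K$, and $|\varphi-u|\le C\eps$ in $\overline Q_T$. On $\G$ we have $v-\varphi=\Lambda\eps(\tilde w-\phi\circ\Pi_\eps)$. By Lemma \ref{lem:max}(ii), this is non-positive on $\mathcal K$ and zero at $\bar z$. It is negative on $\G\setminus\mathcal K$, where $\tilde w<0$. The last assertion follows from \eqref{FD} and $|\D^\alpha\omega|\le C$.
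\end{proof}

\section{Error bounds for general monotone schemes}\label{sec:err}

The grid $\G_h$ may be any non-empty closed subset of $\overline Q_T$, and $C_b(\G_h)$ is the space of bounded continuous functions on it. We write $S[\varphi](t,x):=S(h,t,x,\varphi(t,x),[\varphi]_{t,x})$ and require the following.

\smallskip
\noindent{\bf (S1) (Monotonicity)} There is $\mu\ge0$ such that, for all small $h$, all $v\le v'$ in $C_b(\G_h)$, all $r\in\R$ and all functions $p(t)=e^{\mu t}(A+Bt)$ with $A,B\ge0$,
\[
S(h,t,x,r+p(t),[v+p]_{t,x})\ge S(h,t,x,r,[v']_{t,x})+B/2\qquad\text{in }\G_h^+.
\]

\smallskip
\noindent{\bf (S2) (Consistency)} {\bf (i)} There is a function $E$ with values in $[0,\infty]$ such that, for all $\varphi\in\cC_\eps(K)$,
\[
\big|S[\varphi]-\varphi_t-F[\varphi]\big|\le E(K,h,\eps)\qquad\text{at all }(t,x)\in\G_h^+\text{ with }x\in\Omega^\eps .
\]
{\bf (ii)} If $\Omega$ is bounded, then $\sup_{\G_h^+}|S[\varphi]-\varphi_t-F[\varphi]|\to0$ as $h\to0$ for each $\varphi\in C^2_\delta$.

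\begin{remark}
These conditions correspond to (S1) and (S3) in \cite{PRR}. In \cite{BJ07,PRR} the derivative bounds on the test functions are written without restriction on the order, but they are applied to mollifications of functions with finite $|\cdot|_1$ norm. Definition \ref{def:C} records the bounds which such mollifications satisfy; $N$ is any integer large enough for the truncation analysis. We need no continuity of $S$, no uniqueness for \eqref{S}, and no condition on the dependence of $E$ on $K$.
\end{remark}

Let $u_h\in C_b(\G_h)$ be a solution of \eqref{S}. We denote the errors in the initial and boundary data by
\[
e_h^+:=\sup_{\partial^*\G_h}\max\{u_h-u,0\},\qquad e_h^-:=\sup_{\partial^*\G_h}\max\{u-u_h,0\}.
\]
In the rest of this section, (S1) and (S2) hold and $h$ is small enough, independently of $\eps$.

\subsection{Discrete comparison and estimates near the parabolic boundary}

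\begin{lemma}\label{lem:disc}
Let $\varphi\in C_b(\G_h)$ and $p(t)=e^{\mu t}(A+Bt)$ with $A,B\ge0$, and fix one of the signs $\pm$. If $\pm(u_h-\varphi)\le p$ on $\G_h$, with equality at $\bar z\in\G_h^+$, then $\pm S[\varphi](\bar z)\le-B/2$.
\end{lemma}

\begin{proof}
Apply (S1) at $\bar z$ and use $S[u_h](\bar z)=0$. For the upper sign, take $v=u_h-p$, $v'=\varphi$ and $r=\varphi(\bar z)$. For the lower sign, take $v=\varphi-p$, $v'=u_h$ and $r=u_h(\bar z)$.
\end{proof}

The following estimate is essentially \cite[Lemma 4.5]{PRR}.

\begin{lemma}\label{lem:lateral}
If $\Omega$ is bounded, then $\pm(u_h-u)\le e^{\mu t}e_h^\pm+Cd_\Omega(x)$ in $\G_h$.
\end{lemma}

\begin{proof}
Let $g_\pm:=\Psi_1\pm K\zeta$. By Theorem \ref{thm:wp} and (A2), we can fix $K$ such that $g_-\le u\le g_+$ and $\pm(\partial_tg_\pm+F[g_\pm])\ge2$ in $Q_T$. By (S2)(ii), $\pm S[g_\pm]\ge1$ in $\G_h^+$ for small $h$. Let $A$ be the maximum of $\pm e^{-\mu t}(u_h-g_\pm)$ over $\G_h$. If $A>e_h^\pm$, it is attained in $\G_h^+$, contrary to Lemma \ref{lem:disc} with $B=0$. Hence $A\le e_h^\pm$. It remains to note that $|g_\pm-u|\le2K\zeta\le Cd_\Omega$.
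\end{proof}

We increase $\bar K$ from Theorem \ref{thm:touch}, if necessary, so that $\cC_\eps(\bar K)$ contains all functions $W\pm(m+\eps\omega_0(\cdot-x_1))$ with $|m|\le\eps$ and $x_1\in\R^d$. We then write $E:=E(\bar K,h,\eps)$, and we may assume that $E<\infty$.

A direct comparison with $W$ recovers the known upper bound. It also gives a crude lower bound, which we shall use for small times.

\begin{lemma}\label{lem:easy}
In $\G_h$,
\begin{align}
\label{upper}u-u_h&\le e^{\mu t}\big(e_h^-+C\eps+2tE\big),\\
\label{initial}u_h-u&\le e^{\mu t}\big(e_h^++C\eps+Ct/\eps+2tE\big).
\end{align}
\end{lemma}

\begin{proof}
Fix a sign and $B\ge0$. Let
\[
A:=\sup_{\G_h}\big\{\pm e^{-\mu t}(u_h-W)-Bt\big\},\qquad p(t):=e^{\mu t}(A+Bt).
\]
By Lemma \ref{lem:lateral} and $|W-u|\le C_2\eps$, there is a constant $C'$ such that $\pm e^{-\mu t}(u_h-W)\le e_h^\pm+C'\eps$ at all nodes with $t=0$ or $d_\Omega(x)\le\eps$. Suppose that
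\begin{equation}\label{contra}
A>e_h^\pm+(C'+1)\eps .
\end{equation}
Then $v:=\pm(u_h-W)-p$ has supremum zero, and $v<-\eps$ at those nodes. Choose a node $(t_1,x_1)$ with $v(t_1,x_1)>-\eps$, and let $\omega:=\omega_0(\cdot-x_1)$. Since $v-\eps\omega\le-\eps$ for $|x-x_1|\ge1$, the function $v-\eps\omega$ attains a maximum $m\in(-\eps,0]$ at some node $\bar z=(\bar t,\bar x)$. As $v(\bar z)>-\eps$, we have $\bar t>0$ and $\bar x\in\Omega^\eps$. Lemma \ref{lem:disc} applies to $\varphi:=W\pm(m+\eps\omega)$, and with (S2)(i) it gives
\[
B/2\le E\mp(\varphi_t+F[\varphi])(\bar z).
\]

By \eqref{FD} and $r^\alpha\ge0$, we have $\varphi_t+F[\varphi]\le C''\eps$. Since $\varphi\in\cC_\eps(\bar K)$, we also have $\varphi_t+F[\varphi]\ge-C''/\eps$. Here $C''>0$ does not depend on $B$. Thus \eqref{contra} is impossible for the lower sign with $B=2E+3C''\eps$, and for the upper sign with $B=2E+3C''/\eps$. The resulting bounds on $A$ give \eqref{upper} and \eqref{initial}.
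\end{proof}

\subsection{The two-sided bound}

\begin{theorem}[\,{\bf Symmetric error bound}\,]\label{thm:main}
Assume {\rm(A1)--(A3)}, {\rm(S1)} and {\rm(S2)}. Let $u$ be the solution of \eqref{E}--\eqref{BC}, and let $u_h\in C_b(\G_h)$ be a solution of \eqref{S}. There are constants $C$ and $\bar K$, depending only on $d,P,T,N,\mu$ and the data in {\rm(A1)--(A3)}, such that for all sufficiently small $h$ and all $\eps\in(0,1]$,
\[
-e^{\mu t}\big(e_h^++C\eps+2tE(\bar K,h,\eps)\big)\le u-u_h\le e^{\mu t}\big(e_h^-+C\eps+2tE(\bar K,h,\eps)\big)\qquad\text{in }\G_h .
\]
In particular,
\[
\sup_{\G_h}|u-u_h|\le e^{\mu T}\sup_{\partial^*\G_h}|u-u_h|+C\inf_{0<\eps\le1}\big(\eps+E(\bar K,h,\eps)\big).
\]
\end{theorem}

\begin{proof}
The upper bound is \eqref{upper}. For the lower bound, take $L$ and $C_4$ from Theorem \ref{thm:touch}, and let
\[
B:=2E+3C_4\eps,\qquad A:=\sup_{\G_h}\big\{e^{-\mu t}(u_h-u)-Bt\big\}.
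\]
We use Lemma \ref{lem:lateral} where $d_\Omega(x)\le L\eps$, and \eqref{initial} where $t\le L\eps^2$. This gives a constant $C'$ such that
\[
e^{-\mu t}(u_h-u)-Bt\le e_h^++C'\eps\qquad\text{on }\G_h\cap\Sigma_{L,\eps}.
\]
It suffices to show that $A\le e_h^++(C'+L)\eps$.

Suppose not, and let $v:=u_h-e^{\mu t}(A+Bt)$. Then $\sup_{\G_h}(v-u)=0$, and $v-u\le-L\eps$ on $\G_h\cap\Sigma_{L,\eps}$. Theorem \ref{thm:touch} provides $\varphi\in\cC_\eps(\bar K)$ which touches $v$ from above at a node $\bar z\notin\Sigma_{L,\eps}$. Since $L\ge1$, condition (S2)(i) applies at $\bar z$. With Lemma \ref{lem:disc}, we conclude that
\[
-B/2\ge S[\varphi](\bar z)\ge(\varphi_t+F[\varphi])(\bar z)-E\ge-C_4\eps-E .
\]
This contradicts the choice of $B$.
\end{proof}

\begin{remark}
The proof of the lower bound uses only the inequality $S[\varphi]\ge\varphi_t+F[\varphi]-E$ from (S2)(i), and that of the upper bound only the opposite one. The two sides may therefore have different consistency errors, as in \cite[Theorem 3.1]{BJ07}.
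\end{remark}

\section{Error bounds for some monotone schemes}\label{sec:ex}

For brevity, we assume in this section that the schemes use the exact initial and boundary data.

\subsection{Finite difference schemes of Kushner-Dupuis type}

Suppose that
\[
a^\alpha(t,x)=\sum_{e\in\mathcal E}w_e^\alpha(t,x)\,ee^T,\qquad w_e^\alpha\ge0,
\]
for a finite set $\mathcal E\subset\mathbb Z^d\setminus\{0\}$. The weights are bounded by (A1), and we assume no regularity for them. For diagonally dominant $a^\alpha$, the directions $e_i$ and $e_i\pm e_j$ lead to the scheme of Kushner and Dupuis \cite{KD}. Larger sets lead to the schemes of Bonnans and Zidani \cite{BZ}.

For $x\in\Omega\cap\dx\,\mathbb Z^d$ and $e\in\mathbb Z^d\setminus\{0\}$, let $s_e$ be the smallest $s\in(0,\dx]$ with $x+se\in\partial\Omega$, or $s_e:=\dx$ if there is none. Put
\[
\delta_ev(x):=\frac{v(x+s_ee)-v(x)}{s_e},\qquad\Delta_ev(x):=\frac{2(\delta_ev+\delta_{-e}v)(x)}{s_e+s_{-e}} .
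\]
The boundary points which occur in the scheme are added to the grid. On time levels with spacing $\dt$, we set
\begin{multline}\label{KDscheme}
S[v]:=\frac{v(t,x)-v(t-\dt,x)}{\dt}\\
+\sup_\alpha\Big\{-\sum_{e\in\mathcal E}w_e^\alpha\Delta_ev-\sum_{i=1}^d\big((b_i^\alpha)^+\delta_{e_i}v+(b^\alpha_i)^-\delta_{-e_i}v\big)-c^\alpha v-\ell^\alpha\Big\}.
\end{multline}

\begin{corollary}\label{cor:KD}
For small $\dt$ and $\dx$, the solution of \eqref{KDscheme} satisfies
\[
|u-u_h|\le C\big(\dt^{1/4}+\dx^{1/2}\big)\qquad\text{in }\G_h,
\]
where $C$ also depends on $\mathcal E$.
\end{corollary}

\begin{proof}
Let $2C_0\dt\le1$. On each time level, the map $v\mapsto v-\lambda S[v]$ is a contraction for small $\lambda>0$, so there is a unique bounded solution. The scheme is non-increasing in the values at the other nodes. Adding $p$ to its arguments increases it by at least $(p(t)-p(t-\dt))/\dt-C_0p(t)$, which is at least $B$ if $\mu=2C_0$. This proves (S1).

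Taylor expansion gives (S2)(ii), and (S2)(i) with $N=4$ and
\[
E(K,h,\eps)=CK\big(\dt\,\eps^{-3}+\dx\,\eps^{-1}+\dx^2\eps^{-3}\big).
\]
Indeed, a stencil centred in $\Omega^\eps$ is shortened only if $\eps\le C\dx$, and the additional error $CK\dx\,\eps^{-2}$ is then covered by the last term. Now take $\eps=\max(\dt^{1/4},\dx^{1/2})$ in Theorem \ref{thm:main}.
\end{proof}

The lower bound in \cite[Theorem 4.1]{BJ07} and \cite[Theorem 5.1]{PRR} is of order $\dt^{1/10}+\dx^{1/5}$. Corollary \ref{cor:KD} gives the order of \cite{Kr05,DK07} without the assumption that $\sqrt{w_e^\alpha}$ is Lipschitz. For the Kushner-Dupuis weights, that assumption typically fails where an off-diagonal entry of $a^\alpha$ changes sign.

\subsection{Semi-Lagrangian schemes}

Consider the truncated semi-Lagrangian $\theta$-scheme of \cite{RR}, under the time step restriction which makes it monotone. By \cite[Proposition 5.2]{PRR}, it has a solution and satisfies (S1) and (S2), with
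\[
E(K,h,\eps)=CK\big(|1-2\theta|\,\dt\,\eps^{-3}+\dt^2\eps^{-5}+\dx\,\eps^{-3}\big)
\]
when $\sqrt{\dx}/\eps$ is small. The choice $\eps=\max(\dt^{1/4},\dx^{1/4})$ in Theorem \ref{thm:main} gives the following.

\begin{corollary}
For small $\dt$ and $\dx$, the solution of the monotone truncated semi-Lagrangian scheme satisfies $|u-u_h|\le C(\dt^{1/4}+\dx^{1/4})$ in $\G_h$.
\end{corollary}

In \cite[Corollary 5.3]{PRR}, the lower bound has order $1/10$ in $\dx$.

\begin{remark}[Other stencil lengths]
With linear interpolation and a stencil of length $k$ instead of $\sqrt{\dx}$, the consistency error has the form $CK(\dt\,\eps^{-3}+k^2\eps^{-3}+\dx^2k^{-2}\eps^{-1})$; compare \cite{DJ}. For any scheme which satisfies (S1) and (S2) with this $E$, Theorem \ref{thm:main} bounds the error by $C(\dt^{1/4}+k^{1/2}+\dx/k)$. For $k=\dx^{2/3}$ this is of order $\dt^{1/4}+\dx^{1/3}$.
\end{remark}

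\subsection{Optimality}

It is known that the order $1/2$ in space is optimal already for linear equations \cite{Kr05,DK05}. We include a short example which satisfies the barrier assumption.

\begin{example}\label{ex:sharp}
Let $\Omega=(-1,1)$ and $T=1$, and consider $u_t-b(x)u_x=0$ with
\[
b(x)=\operatorname{sign}(x)\big(|x|-\tfrac12\big)^+,\qquad\Psi_0(x)=|x|-1,\qquad\Psi_1=0.
\]
Then (A1)--(A3) hold with $\zeta=2e^t(1-x^2)$ on $\overline Q_T$, and $u(t,0)=-1$. For $1/\dx$ an even integer, $\dx\le\frac18$ and $\dt=\dx^2$, we use the Lax-Friedrichs type scheme
\[
U_j^i=(1-\dx)U_j^{i-1}+\frac{\dx}2\Big[(1+b(x_j))U^{i-1}_{j+1}+(1-b(x_j))U_{j-1}^{i-1}\Big].
\]
After division by $\dt$, it satisfies (S1) and (S2) with $E=CK(\dx\,\eps^{-1}+\dx^2\eps^{-3})$. Theorem \ref{thm:main} gives $|u-u_h|\le C\dx^{1/2}$.

Conversely, let $X$ be the Markov chain with these transition probabilities, started at $0$ and absorbed at $\pm1$, and let $i_*:=1/\dt$. Then $u_h(1,0)-u(1,0)=\mathbb E|X_{i_*}|$. Let $\tau$ be the first time at which $|X|=\frac12$, and $Y_i:=X_{i\wedge\tau}$. Since $|X|$ is a submartingale, $\mathbb E|X_{i_*}|\ge\mathbb E|Y_{i_*}|$. Moreover,
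\[
\mathbb EY_{i+1}^2-\mathbb EY_i^2=\dx^3\,\mathbb P(\tau>i),\qquad\mathbb EY_{i+1}^4-\mathbb EY_i^4\le6\dx^3\,\mathbb EY_i^2+\dx^5 .
\]
Hence $\mathbb EY_i^2\le\dx$ for $i\le i_*$, and $\mathbb P(\tau\le i_*)\le4\dx\le\frac12$. It follows that $\mathbb EY_{i_*}^2\ge\dx/2$ and $\mathbb EY_{i_*}^4\le7\dx^2$. By H\"older's inequality,
\[
u_h(1,0)-u(1,0)\ge\frac{(\mathbb EY_{i_*}^2)^{3/2}}{(\mathbb EY_{i_*}^4)^{1/2}}\ge\frac18\,\dx^{1/2}.
\]
Replacing $\Psi_0$ by $-\Psi_0$ reverses the sign of the error. Both bounds in Theorem \ref{thm:main} are therefore attained up to a constant factor.
\end{example}

\section{Conclusion}\label{sec:concl}

For monotone approximations of HJB equations, the lower error bound has the same order as Krylov's upper bound, both on $\R^d$ and in the domains considered in \cite{PRR}. Continuous dependence estimates for the scheme are not needed for this. The rate of convergence of switching systems plays no role in the argument, and we make no claim about it.

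Two restrictions remain. Convexity of $F$ is essential, because the proof of Theorem \ref{thm:touch} uses one control at all contact points, so Isaacs equations are not covered. The barrier is still required, both to extend $u$ and to control $u_h$ near the boundary. Error bounds for boundary conditions which hold only in the viscosity sense would need further ideas.

\appendix

\section{Background definitions and results}

\begin{definition}[\,{\bf Parabolic superjet, \cite[Section 8]{CIL}}\,]
We write $(q_0,q,Y)\in\mathcal P^{2,+}U(t,x)$ if
\[
U(t+s,x+y)\le U(t,x)+q_0s+q\cdot y+\tfrac12y^TYy+o(|s|+|y|^2)\qquad\text{as }(s,y)\to0.
\]
For a viscosity subsolution, the differential inequality holds with $(q_0,q,Y)$ in place of $(U_t,DU,D^2U)$.
\end{definition}

\begin{theorem}[\,{\bf Alexandrov's theorem, \cite[Sections 6.3 and 6.4]{EG}}\,]\label{thm:alex}
A convex function on $\R^n$ has a second order Taylor expansion at almost every point. Its distributional Hessian is a positive semi-definite matrix of Radon measures, and the density of the absolutely continuous part is the pointwise Hessian.
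\end{theorem}

\begin{theorem}[\,{\bf McShane's theorem, \cite{McS}}\,]\label{thm:mcshane}
A bounded real Lipschitz function on a subset of a metric space extends to the whole space with the same bound and the same Lipschitz constant.
\end{theorem}

We apply the last result componentwise, with the metric $|x-y|+|t-s|^{1/2}$.

\end{document}
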